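\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\title{Gap edges and impurity levels of periodic lattice operators\\ in dimension $d\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{defini}{Definition}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}

\newcommand{\CM}{{\mathbb C}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\TM}{{\mathbb T}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\Rr}{{\mathcal R}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Ker}{\mbox{\rm Ker}}
\newcommand{\Ran}{\mbox{\rm Ran}}
\newcommand{\dist}{\mbox{\rm dist}}
\newcommand{\Proof}{\noindent{\bf Proof:} }
\newcommand{\EndProof}{\hfill$\Box$\vspace{.2cm}}

\begin{document}

\maketitle

\begin{abstract}
This paper determines all period lattices in $\ZM^3$ for which every real periodic potential has its spectral gap edges at finitely many quasimomenta. For rectangular lattices the condition is that the three periods be pairwise coprime. The potential is not assumed to be generic, small or symmetric. The same lattices are characterized by the property that rapidly decaying impurities create only finitely many levels in the gaps. In every dimension $d\geq 3$, the corresponding condition on the periods forces the Fermi surface at a gap edge to have dimension at most $d-3$. The proof uses time reversal at complex infinity of the Fermi variety.
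\end{abstract}


\section{Introduction}

This work is concerned with the thresholds of a tight-binding Hamiltonian $H=H_0+V$ on $\ell^2(\ZM^d)$, $d\geq 3$. Here $V$ is a decaying impurity potential and
$$
(H_0\phi)(n)\;=\;\sum_{j=1}^d\bigl(\phi(n+e_j)+\phi(n-e_j)\bigr)\;+\;W(n)\,\phi(n)
$$
describes a crystal. The potential $W$ is real and periodic with respect to a subgroup $\Gamma\subset\ZM^d$ of finite index. The spectrum $\sigma(H_0)$ is a finite union of intervals, and its boundary points will be called {\em gap edges}. The question is whether a gap edge is reached at only finitely many quasimomenta or, for instance, along a curve. In the second case an arbitrarily weak impurity in a three-dimensional crystal can bind infinitely many states.

\subsection{Main Results}

Bellissard and Schulz-Baldes \cite{BS} developed the scattering theory of lattice operators in dimension $d\geq 3$, up to a Levinson theorem, for a single band given by a Morse function with one maximum and one minimum. When the bands are produced by a periodic potential, their shape at the thresholds is no longer at one's disposal, and determining it is a long-standing problem (see the survey \cite{Kuc}). In dimension one all gap edges are non-degenerate, and a localized impurity creates finitely many levels in each gap \cite{Rof}. In any dimension the bottom of the spectrum is non-degenerate \cite{KS}. For the other edges there are results for generic potentials, see \cite{KR} and the recent paper of Tao and Yang \cite{TY}. Bounds on the number of impurity levels, such as those of \cite{HS}, take non-degeneracy as a hypothesis.

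\vspace{.2cm}

Much less is known for {\em every} potential. Filonov and Kachkovskiy \cite{FK1} proved that the band extrema of periodic elliptic operators on $\RM^2$ are isolated. They stressed that their method is specific to two dimensions, and showed that the statement fails for a chessboard potential on $\ZM^2$. On $\ZM^d$, Liu \cite{Liu} proved that the extremal sets have dimension at most $d-2$ if $\Gamma=q_1\ZM\oplus\ldots\oplus q_d\ZM$ with $\gcd(q_1,\ldots,q_d)=1$. The same bound is obtained for a large class of lattices in \cite{FK2}. This gives finiteness for $d=2$, but allows curves for $d=3$. For gap edges, the three-dimensional problem is solved here for all period lattices. The answer is the following arithmetic condition.

\begin{defini}
The lattice $\Gamma$ is called admissible if $e_i\in\Gamma+\ZM(e_i\pm e_j)$ for all $i\neq j$ and both signs.
\end{defini}

\noindent A rectangular lattice is admissible exactly when its periods are pairwise coprime. A lattice of prime index is admissible as soon as it contains none of the vectors $e_i\pm e_j$. The results are the following.

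\begin{itemize}
\item If $d\geq 3$ and $\Gamma$ is admissible, then for every real $W$ the Fermi surface at each gap edge has dimension at most $d-3$ (Theorem~\ref{theo-main}). In particular, it is finite for $d=3$. The same holds, at every energy, for the critical points of simple bands.

\item For $d=3$, admissibility is necessary and sufficient for each of the following statements to hold for all real $\Gamma$-periodic $W$ (Theorem~\ref{theo-class}): the gap edges are attained at finitely many points; every rapidly decaying impurity creates finitely many eigenvalues outside $\sigma(H_0)$; the Liouville property holds at all gap edges.

\item If $\Gamma$ has prime index and no short vectors, and $W$ is even, the gap edges are attained at finitely many points in every dimension (Theorem~\ref{theo-even}).
\end{itemize}

\noindent Several questions remain open. For $d\geq 4$ and general $W$ it is not decided whether the bound $d-3$ can be lowered. An extremum of a band which lies inside the spectrum and is attained at a band crossing is not covered, in contrast to the bounds of \cite{FK1,FK2,Liu}. Embedded eigenvalues of $H$ and operators on $\RM^d$ are not treated.

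\subsection{Strategy of proofs}

At a gap edge all Bloch waves have zero velocity. This condition is algebraic and makes sense for complex quasimomenta. If it holds on a set of positive dimension, it therefore holds at points arbitrarily close to infinity. Continuation to large complex quasimomenta is also the basis of \cite{FK1,FK2,Liu}. The description of the Fermi variety at infinity by free sheets and averaged one-dimensional potentials goes back to Gieseker, Kn\"orrer and Trubowitz \cite{GKT} and to B\"attig \cite{Bat}.

\vspace{.2cm}

The bound $d-2$ of \cite{Liu} comes from the fact that edges are singular points of the Fermi variety. This fact cannot give more, because the singular locus does have dimension $d-2$ when two sheets cross, as they do for $W=0$. One has to show that a crossing cannot consist of waves with zero velocity.

\vspace{.2cm}

The new argument is as follows. At complex quasimomenta the Bloch matrix is not self-adjoint. Near a crossing, zero velocity forces its right null vector to be concentrated on one of the two sheets and its left null vector on the other. Each point of zero velocity thus carries a sign, which tells which sheet is the first one. Time reversal exchanges the two sheets and reverses the sign. For admissible $\Gamma$, a set of dimension $d-2$ is shown to have a piece near infinity which is both connected and invariant under time reversal. This is a contradiction.

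\vspace{.2cm}

For the converse, a strong potential with one exceptional site per cell is tuned so that a band takes its minimum on a curve. The statements on impurity levels then follow from quadratic form arguments.

\vspace{.2cm}

\noindent {\bf Notations:} Quasimomenta are written multiplicatively, $z_j=e^{\imath k_j}$, so that $\TM^d$ is the unit torus in $(\CM^*)^d$. Products in $(\CM^*)^d$ are taken componentwise and $z^n=z_1^{n_1}\cdots z_d^{n_d}$. Constants $c,C>0$ may change from line to line. The facts from complex geometry used below are listed in Appendix~\ref{app}.


\section{Analysis of the periodic Hamiltonian}

\subsection{The Bloch matrix and time reversal}

Let $G=\{\eta\in\TM^d\,|\,\eta^\gamma=1\mbox{ for all }\gamma\in\Gamma\}$ be the character group of $\ZM^d/\Gamma$. By duality, $\Gamma$ is admissible if and only if
\begin{equation}
\label{eq-adm}
\eta\in G\,,\quad i\neq j\,,\quad \eta_i=\eta_j^{\pm1}
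\qquad\Longrightarrow\qquad \eta_i=\eta_j=1\;.
\end{equation}
This property is preserved by permutations and reflections of the coordinates of $\ZM^d$. These will be applied freely to $\Gamma$ and $W$. The reflection of $n_j$ replaces $z_j$ by $z_j^{-1}$.

\vspace{.2cm}

Fix $E\in\RM$ and write $W(n)=\sum_{\eta\in G}\widehat W(\eta)\,\eta^n$. On Bloch waves $\phi(n)=\sum_{\eta\in G}c_\eta\,(\eta z)^n$ the operator $H_0-E$ acts through the matrix $M(z)$ on $\CM^G$ given by
\begin{equation}
\label{eq-M}
(M(z)c)_\eta\;=\;\bigl(p(\eta z)-E\bigr)\,c_\eta+\sum_{\eta'\in G}\widehat W(\eta/\eta')\,c_{\eta'}\;,
\qquad
p(z)\;=\;\sum_{j=1}^d\bigl(z_j+z_j^{-1}\bigr)\;.
\end{equation}
It is self-adjoint for $z\in\TM^d$, and the Fourier transform identifies $H_0-E$ with the direct integral of $M(z)$ over $\TM^d/G$. The {\em Fermi surface} is
$$
\Sigma_E\;=\;\{z\in\TM^d\,|\,\det M(z)=0\}\;.
$$
For $\omega\in G$, the matrices $M(\omega z)$ and $M(z)$ are conjugate by a constant permutation matrix. Time reversal will be used in combination with these translations. Set
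$$
\tau_\omega(z)\;=\;\overline{\omega z}\;,\qquad (K_\omega c)_\eta\;=\;\overline{c_{\omega/\eta}}\;.
$$
Both maps are involutions and $K_\omega$ is antiunitary. Since $W$ and $E$ are real, \eqref{eq-M} gives
\begin{equation}
\label{eq-TR}
M(\tau_\omega(z))\;=\;K_\omega\,M(z)\,K_\omega\;.
\end{equation}
Note that $\tau_\omega$ does not change the moduli $|z_j|$.

\subsection{Stationary points}

\begin{defini}
Let $A$ be a holomorphic function with values in the square matrices. A point is called stationary for $A$ if, at this point, $\Ker(A)\neq\{0\}$ and
$$
\langle c'|\,dA\,|c\rangle\;=\;0\qquad\mbox{for all }\;c\in\Ker(A)\,,\;\;c'\in\Ker(A^*)\;.
$$
The set of stationary points of $M$ in $(\CM^*)^d$ is denoted by $Z_E$.
\end{defini}

\noindent Stationarity is unaffected by holomorphic changes of variables, and by multiplying $A$ on either side by an invertible holomorphic matrix. At a stationary point,
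\begin{equation}
\label{eq-det}
\det A\;=\;0\;,\qquad d\det A\;=\;0\;.
\end{equation}
Indeed, $d\det A=\mbox{\rm Tr}(\mbox{\rm adj}(A)\,dA)$, and the adjugate of a singular matrix is either zero or of the form $|c\rangle\langle c'|$ with $c,c'$ as above.

\begin{lemma}
\label{lem-Z}
The set $Z_E$ is constructible and invariant under $G$ and all $\tau_\omega$. It contains every $z\in\Sigma_E$ at which $E$ is a simple eigenvalue whose band function has vanishing gradient. If $E$ is a gap edge, then $\Sigma_E\subset Z_E$.
\end{lemma}

\Proof The complement of $Z_E$ in $\{\det M=0\}$ is the projection of the set of triples $(z,c,r)$, with $r$ a row vector, such that $Mc=0$, $rM=0$ and $r\,dM\,c\neq0$. Hence $Z_E$ is constructible. The invariance follows from the symmetries of $M$.

Let $z\in\Sigma_E$ and vary one real component $k_j$. By Rellich's theorem the eigenvalues of $M$ passing through $0$ form analytic branches, whose slopes are the eigenvalues of the compression of $\partial_{k_j}M$ to $\Ker(M)$. This proves the claim on simple bands. If one slope is not zero, then $E$ is an interior point of $\sigma(H_0)$. So at a gap edge all the compressions vanish.
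\EndProof

\begin{theo}
\label{theo-main}
Let $d\geq3$, let $\Gamma$ be admissible and let $W$ be real and $\Gamma$-periodic. Then $Z_E$ has complex dimension at most $d-3$ for every $E\in\RM$. In particular, at each gap edge $\Sigma_E$ has real dimension at most $d-3$, and is finite if $d=3$.
\end{theo}

The proof occupies the next four subsections, in which $\Gamma$ is assumed to be admissible.

\subsection{Resonant sheets at infinity}

Consider a sequence $z^\nu\in(\CM^*)^d$ in which each coordinate tends to $\infty$ or to a nonzero number, and for which all quotients $z_i^\nu/z_j^\nu$ and all $p(\eta z^\nu)$, $\eta\in G$, converge in $\CM\cup\{\infty\}$. An index $j$ is called unbounded if $z_j^\nu\to\infty$. Two unbounded indices are equivalent if the quotient of their coordinates has a finite nonzero limit. The equivalence classes are called {\em scales} and are ordered by the size of their coordinates. The sequence is called {\em escaping} if it has at least $d-2$ scales and $p(z^\nu)$ is bounded. Its {\em resonant set} is
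$$
\Rr\;=\;\{\eta\in G\,|\,p(\eta z^\nu)\mbox{ is bounded}\}\;\ni\;1\;.
$$

\begin{lemma}
\label{lem-res}
For an escaping sequence one of the following holds.

\vspace{.1cm}

\noindent {\rm (a)} All indices are unbounded and $\Rr=\{1\}$.

\vspace{.1cm}

\noindent {\rm (b)} All indices are unbounded and $\Rr=\{1,\omega\}$. There are indices $i,l$ with $\omega_i\neq\omega_l$ such that the other $d-2$ indices lie in distinct scales.

\vspace{.1cm}

\noindent {\rm (c)} Exactly one index $l$ is bounded and $\Rr=\{\eta\in G\,|\,\eta_j=1\mbox{ for }j\neq l\}$. There is $i\neq l$ such that the other $d-2$ indices lie in distinct scales.
\end{lemma}

\Proof In each scale choose a reference coordinate, and let $\xi_j\neq0$ be the limit of $z_j^\nu$ divided by the reference coordinate of its scale. If $S_1$ is the largest scale, then
\begin{equation}
\label{eq-top}
\sum_{j\in S_1}\eta_j\,\xi_j\;=\;0\;,\qquad \eta\in\Rr\;.
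\end{equation}
If $\eta,\eta'\in\Rr$ differ at an unbounded index and $S$ is the largest scale on which they differ, the boundedness of $p(\eta z^\nu)-p(\eta'z^\nu)$ gives
\begin{equation}
\label{eq-low}
\sum_{j\in S}(\eta_j-\eta'_j)\,\xi_j\;=\;0\;.
\end{equation}
Thus neither $S_1$ nor $S$ is a singleton. As there are at least $d-2$ scales, $S_1$ has two or three elements. It will also be used that for nonzero $a_1,a_2,a_3\in\CM$ the equation
\begin{equation}
\label{eq-tri}
\alpha\,a_1+\beta\,a_2\;=\;a_3\;,\qquad|\alpha|=|\beta|=1\;,
\end{equation}
has at most two solutions $(\alpha,\beta)$, since two circles with distinct centers meet in at most two points.

\vspace{.1cm}

Let $|S_1|=3$. Then all indices are unbounded and the other scales are singletons. By \eqref{eq-low} an element of $\Rr$ is determined by its restriction to $S_1$. If $\eta/\eta'$ is constant on $S_1$, it equals $1$ there by \eqref{eq-adm}. So an element of $\Rr$ is determined by the ratios of its three components in $S_1$. Now \eqref{eq-top} is an equation of type \eqref{eq-tri} for these ratios, and $|\Rr|\leq2$. Hence (a) holds, or (b) holds with $i,l\in S_1$.

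\vspace{.1cm}

Let $|S_1|=2$. By \eqref{eq-top} and $1\in\Rr$, each $\eta\in\Rr$ is constant on $S_1$, hence equal to $1$ there. If all other scales are singletons, \eqref{eq-low} shows that $\eta_j=1$ for all unbounded $j$. At most one index is bounded, so (a) or (c) holds.

Otherwise there is exactly one further scale $\{l,m\}$ with two elements, and all indices are unbounded. By \eqref{eq-low} an element $\eta\in\Rr$ is determined by $(\eta_l,\eta_m)$ and satisfies
$$
\eta_l\,\xi_l+\eta_m\,\xi_m\;=\;\xi_l+\xi_m\;.
$$
If the right side vanishes, then $\eta_l=\eta_m$ and $\eta=1$. If not, $|\Rr|\leq2$ by \eqref{eq-tri}, and a second element $\omega$ has $\omega_l\neq1$. Hence (a) holds, or (b) holds with $i\in S_1$.
\EndProof

\subsection{Reduction to two variables}

Fix an escaping sequence of type (b) or (c). Relabel the indices so that $i=1$, $l=2$ and the scales of $t=(t_3,\ldots,t_d)=(z_3,\ldots,z_d)$ decrease. Introduce
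$$
u(z)\;=\;
\left\{
\begin{array}{ll}
\bigl(\,p(z)\,,\,p(\omega z)\,\bigr) & \mbox{in case (b)}\,,\\[1mm]
\bigl(\,p(z)-z_2-z_2^{-1}\,,\,z_2\,\bigr) & \mbox{in case (c)}\,,
\end{array}
\right.
\qquad\quad
u^0\;=\;\lim_\nu u(z^\nu)\;\in\;\CM^2\;.
$$
Write $M$ in blocks $M_{11},M_{12},M_{21},M_{22}$ with respect to $\CM^G=\CM^{\Rr}\oplus\CM^{G\setminus\Rr}$. The off-diagonal blocks are constant. The block $M_{11}$ is a function of $u$ alone and will be denoted by $A_0(u)$.

\vspace{.2cm}

Put $y=(z_1,z_2)$ in case (b) and $y=z_1$ in case (c). With the convention $t_{d+1}=1$, let
$$
T_L\;=\;\{t\in(\CM^*)^{d-2}\,|\;|t_j|>L\,|t_{j+1}|\mbox{ for }3\leq j\leq d\}\;.
$$
This set is connected, being the image of a convex set under the exponential map. For an open ball $B$ centered at $u^0$ and a constant $R$, set
$$
\Omega(B,L)\;=\;\{z\in(\CM^*)^d\,|\;u(z)\in B\,,\;t\in T_L\,,\;|y_j|>R\mbox{ for all components of }y\}\;.
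$$
It contains $z^\nu$ for all large $\nu$.

\begin{lemma}
\label{lem-chart}
There are a ball $B_0$ and a constant $R$ such that the following holds for all large $L$.

\vspace{.1cm}

\noindent {\rm (i)} The map $z\mapsto(u,t)$ is biholomorphic from $\Omega(B_0,L)$ onto $B_0\times T_L$.

\vspace{.1cm}

\noindent {\rm (ii)} The Schur complement $A=M_{11}-M_{12}M_{22}^{-1}M_{21}$ is holomorphic on $\Omega(B_0,L)$ and has the same stationary points there as $M$. Moreover,
\begin{equation}
\label{eq-conv}
\lim_{L\to\infty}\;\sup_{B_0\times T_L}\;\|A(u,t)-A_0(u)\|\;=\;0\;.
\end{equation}
\end{lemma}

\Proof Take any ball $B_0$ centered at $u^0$, with closure disjoint from $\{u_2=0\}$ in case (c). Since $\omega_1\neq\omega_2$ in case (b), the equations defining $u$ can be rewritten in both cases as
\begin{equation}
\label{eq-fix}
y\;=\;\Lambda\,t\;+\;\Phi(u,y^{-1},t^{-1})\;,
\end{equation}
with linear maps $\Lambda,\Phi$ and componentwise inverses. In case (c) this is supplemented by $z_2=u_2$. Along the given sequence the components of $y$ tend to infinity while $\Phi$ stays bounded. So each component of $\Lambda$ is a nonzero linear form. On $T_L$, with $L$ large, such a form is dominated by its first nonzero term and has modulus at least $cL$.

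For $R$ large, the right side of \eqref{eq-fix} is a contraction in $y$ on the set $\{|y_j|\geq R\}$. For $L$ large it maps this set into its interior. Thus \eqref{eq-fix} has exactly one solution for each $(u,t)\in B_0\times T_L$. A holomorphic bijection between open subsets of $\CM^d$ is biholomorphic, which proves (i). It also follows that $|y_j|\geq cL-C$ on $\Omega(B_0,L)$.

\vspace{.1cm}

Next, for $\eta\notin\Rr$ the function $|p(\eta z)|$ tends to infinity uniformly on $\Omega(B_0,L)$ as $L\to\infty$. Otherwise one could extract a new escaping sequence, with the same bounded indices, whose resonant set contains $\Rr\cup\{\eta\}$. This is excluded by Lemma~\ref{lem-res}. Hence $M_{22}^{-1}\to0$ uniformly, which gives \eqref{eq-conv}. Finally, $M$ is obtained from $A\oplus M_{22}$ by multiplying with invertible holomorphic triangular matrices, so the stationary points agree.
\EndProof

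\subsection{Nodes of the limit matrix}

The next lemma shows that each singular point of the curve $\det A_0=0$ is a node fixed by a time reversal, which exchanges its two branches.

\begin{lemma}
\label{lem-node}
Suppose that $\det A_0$ and $d\det A_0$ vanish at $u^0$. Then $A_0(u^0)$ is self-adjoint, and there is $\omega\in\Rr$ such that $\tau=\tau_\omega$ and $K=K_\omega$ have the following properties.

\vspace{.1cm}

\noindent {\rm (i)} All sets $\Omega(B,L)$ are invariant under $\tau$, and $\CM^\Rr$ is invariant under $K$.

\vspace{.1cm}

\noindent {\rm (ii)} The kernel of $A_0(u^0)$ has an orthonormal basis $f_+,f_-$ with $Kf_\pm=f_\mp$.

\vspace{.1cm}

\noindent {\rm (iii)} In this basis the compression of $dA_0(u^0)$ to the kernel is $\mbox{\rm diag}(\ell_+,\ell_-)$, where $\ell_\pm$ are linearly independent linear forms on $\CM^2$.

\vspace{.1cm}

\noindent In particular, $u^0$ is a non-degenerate critical point of $\det A_0$.
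\end{lemma}

\Proof In case (b), put $w=\widehat W(1)-E\in\RM$ and $a=\widehat W(\omega)$. Then
$$
A_0(u)\;=\;\begin{pmatrix}u_1+w&\overline a\\ a&u_2+w\end{pmatrix}\;.
$$
The hypothesis means that $u^0=(-w,-w)$ and $a=0$. The map $\tau_\omega$ acts on $u$ by $(u_1,u_2)\mapsto(\overline{u_2},\overline{u_1})$, an isometry fixing $u^0$. The map $K_\omega$ exchanges the two standard basis vectors of $\CM^\Rr$. Taking these as $f_\pm$ gives (i) to (iii).

\vspace{.1cm}

In case (c), $\eta\mapsto\eta_2$ identifies the group $\Rr$ with the $q$th roots of unity, $q=|\Rr|$. The formula $\phi(m)=\sum_{\eta\in\Rr}c_\eta(\eta_2u_2)^m$ identifies $\CM^\Rr$ with the sequences on $\ZM$ satisfying $\phi(m+q)=u_2^q\,\phi(m)$. Then $A_0(u)=h(u_2)-\mu$, where $\mu=E-u_1$ and $h$ is the Bloch matrix of the one-dimensional operator with the real $q$-periodic potential $m\mapsto\sum_{\eta\in\Rr}\widehat W(\eta)\,\eta_2^m$. By one-dimensional Floquet theory \cite[Chapter 7]{Tes},
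$$
\det\bigl(\mu-h(u_2)\bigr)\;=\;D(\mu)-u_2^q-u_2^{-q}
$$
with a polynomial $D$. Let $\zeta=u_2^0$. The vanishing of the $u_2$-derivative gives $\zeta^{2q}=1$, so $h(\zeta)$ is self-adjoint. The remaining two conditions say that $E-u_1^0$ is a multiple eigenvalue of $h(\zeta)$. Hence $u_1^0$ is real, and the kernel of $A_0(u^0)$ is the whole two-dimensional solution space of the second order recurrence.

Let $\omega\in\Rr$ be the element with $\omega_2=\zeta^{-2}$. Then $\tau_\omega$ acts on $u$ by $(u_1,u_2)\mapsto(\overline{u_1},\zeta^2\,\overline{u_2})$, again an isometry fixing $u^0$. The map $K_\omega$ preserves $\CM^\Rr$, and at $u^0$ it is the conjugation $\phi\mapsto\overline\phi$. For $c$ in the kernel, the constancy of the Wronskian gives
$$
\langle c|\,\imath\zeta h'(\zeta)\,|c\rangle
\;=\;\frac{\imath}{q}\sum_{m=1}^q\overline{\phi(m)}\,\bigl(\phi(m+1)-\phi(m-1)\bigr)
\;=\;\imath\,\bigl(\,\overline{\phi(0)}\,\phi(1)-\overline{\phi(1)}\,\phi(0)\bigr)\;.
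$$
This Hermitian form is non-degenerate and changes sign under conjugation. It therefore has eigenvalues $\pm a\neq0$ with orthonormal eigenvectors $f_+$ and $f_-=Kf_+$. This gives (iii) with $\ell_\pm=du_1\pm a\,du_2/(\imath\zeta)$.

\vspace{.1cm}

In both cases $A_0(u^0)$ is invertible on the orthogonal complement of its kernel. So the quadratic part of $\det A_0$ at $u^0$ is a nonzero multiple of $\ell_+\ell_-$.
\EndProof

\subsection{Conclusion of the proof of Theorem~\ref{theo-main}}

\noindent {\bf Proof} of Theorem~\ref{theo-main}: Suppose that $\dim Z_E\geq d-2$. Then $Z_E$ contains a nonempty Zariski open subset $Y^0$ of an irreducible variety $Y\subset(\CM^*)^d$ of dimension $d-2$.

\vspace{.1cm}

\noindent {\bf (i) An escaping sequence of stationary points:} The projection of $Y^0$ to a suitable set of $d-2$ coordinates has dense image. So there are points $z^\nu\in Y^0$ for which these coordinates tend to infinity in distinct scales. Pass to a subsequence and reflect the coordinates tending to zero. Since $M(z^\nu)$ is singular, $p(\eta z^\nu)$ is bounded for some $\eta\in G$. After replacing $Y$ by $\eta Y$, the sequence is escaping.

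It is not of type (a). Indeed, in that case unit vectors $c\in\Ker(M(z^\nu))$ and $c'\in\Ker(M(z^\nu)^*)$ concentrate on the component $\eta=1$. As $\partial_{z_1}M=\mbox{\rm diag}(\eta_1-\overline{\eta_1}z_1^{-2})$, one would get $|\langle c'|\partial_{z_1}M|c\rangle|\to1$, contrary to stationarity.

Thus Lemma~\ref{lem-chart} applies. By \eqref{eq-det}, \eqref{eq-conv} and the Cauchy estimates, $\det A_0$ and $d\det A_0$ vanish at $u^0$. So Lemma~\ref{lem-node} applies as well. In the sequel $\Omega=\Omega(B,L)$, where first $B$ is chosen small and then $L$ large.

\vspace{.1cm}

\noindent {\bf (ii) The sign of a stationary point:} Consider on $\CM^\Rr$ the Hermitian form
$$
\chi(c)\;=\;|\langle f_+|c\rangle|^2-|\langle f_-|c\rangle|^2\;.
$$
The claim is that $\chi(c)\neq0$ for all $z\in Z_E\cap\Omega$ and all unit vectors $c\in\Ker(A(z))$. Suppose this fails for arbitrarily small $B$ and large $L$. At each offending point choose also a unit vector $c'\in\Ker(A(z)^*)$, and pass to a limit using \eqref{eq-conv} and the Cauchy estimates. This yields unit vectors $c=c_+f_++c_-f_-$ and $c'=c'_+f_++c'_-f_-$ with
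$$
|c_+|^2\;=\;|c_-|^2\;=\;\frac12\;,\qquad
0\;=\;\langle c'|\,dA_0(u^0)\,|c\rangle\;=\;\overline{c'_+}\,c_+\,\ell_+\;+\;\overline{c'_-}\,c_-\,\ell_-\;.
$$
The independence of $\ell_\pm$ forces $c'=0$, which is absurd.

The unit sphere of $\Ker(A(z))$ is connected, so $\chi$ has a constant sign $s(z)\in\{\pm1\}$ on it. Limits of unit null vectors are unit null vectors, so $s$ is continuous on $Z_E\cap\Omega$. By \eqref{eq-TR} and Lemma~\ref{lem-node}(i), $A(\tau(z))=KA(z)K$. By Lemma~\ref{lem-node}(ii), $\chi(Kc)=-\chi(c)$. Therefore
\begin{equation}
\label{eq-sign}
s(\tau(z))\;=\;-\,s(z)\;,\qquad z\in Z_E\cap\Omega\;.
\end{equation}

\noindent {\bf (iii) Connectedness:} Since $u^0$ is a non-degenerate critical point of $\det A_0$, the function $\det A(\,\cdot\,,t)$ has for each $t\in T_L$ exactly one critical point $u(t)$ in $B$, and it depends holomorphically on $t$ (Lemma~\ref{lem-crit}). The graph $\Cc\subset\Omega$ of $t\mapsto u(t)$ is a connected complex manifold of dimension $d-2$. By \eqref{eq-det},
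$$
\emptyset\;\neq\;Y^0\cap\Omega\;\subset\;Z_E\cap\Omega\;\subset\;\Cc\;.
$$
As $Y^0$ also has dimension $d-2$, the analytic subset $Y\cap\Cc$ of $\Cc$ has interior points. Hence $\Cc\subset Y$. Then $\Cc\setminus Y^0=\Cc\cap(Y\setminus Y^0)$ is a proper analytic subset of $\Cc$. So $Y^0\cap\Omega$ is connected and dense in $\Cc$, and $Z_E\cap\Omega$ is connected too. Thus $s$ is constant, which contradicts \eqref{eq-sign}.

\vspace{.1cm}

This proves $\dim Z_E\leq d-3$. The statement on gap edges follows from Lemma~\ref{lem-Z}.
\EndProof

\subsection{Even potentials in arbitrary dimension}

For even $W$ the matrix $M(z)$ is symmetric, so its left and right null vectors cannot be concentrated on different sheets. For lattices of prime index this can be combined with Chebotar\"ev's theorem \cite{SL}: if $q$ is prime, every square submatrix of $(e^{2\pi\imath mb/q})_{m,b\in\ZM/q\ZM}$ is invertible.

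\begin{theo}
\label{theo-even}
Let $\Gamma\subset\ZM^d$ have prime index and contain no nonzero vector with $\sum_j|\gamma_j|\leq2$. Let $W$ be real and $\Gamma$-periodic with $W(-n)=W(n)$. Then $Z_E$ is finite for every $E\in\RM$. In particular, $\Sigma_E$ is finite at each gap edge.
\end{theo}

\Proof Let $q$ be the index and $\theta=e^{2\pi\imath/q}$. Then $G=\{(\theta^{mb_1},\ldots,\theta^{mb_d})\,|\,m\in\ZM/q\ZM\}$, and the residues $\pm b_j$ are all distinct. If $Z_E$ is infinite, it contains a sequence $z^\nu$ leaving every compact subset of $(\CM^*)^d$. After passing to a subsequence and reflecting, all $|z^\nu_j|\geq1$, the maximum $r_\nu$ of these moduli tends to infinity, and $z^\nu/r_\nu\to\xi\neq0$. Set
$$
I\;=\;\{j\,|\,\xi_j\neq0\}\;,\qquad J\;=\;\Bigl\{m\;\Big|\;\sum_{j\in I}\theta^{mb_j}\xi_j=0\Bigr\}\;.
$$
One may assume that unit vectors $c^\nu\in\Ker(M(z^\nu))$ converge to some $c$. Dividing $M(z^\nu)$ by $r_\nu$ shows that $c$ is supported in $J$. By symmetry, $\overline{c^\nu}\in\Ker(M(z^\nu)^*)$. So stationarity in the variable $z_j$ gives in the limit
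$$
\sum_{m\in J}c_m^2\,\theta^{mb_j}\;=\;0\;,\qquad j\in I\;.
$$
Thus both the rows and the columns of $(\theta^{mb_j})_{m\in J,\,j\in I}$ are linearly dependent. By Chebotar\"ev's theorem this matrix has rank $\min\{|I|,|J|\}$, a contradiction.
\EndProof


\section{Bound states of a decaying perturbation}

In this section $V$ is a real multiplication operator. It is called {\em rapidly decaying} if $(1+|n|)^kV(n)$ is bounded for every $k$. The first two subsections relate the number of eigenvalues of $H=H_0+V$ near a gap edge to the Fermi surface. Then curves of edge points are constructed for all non-admissible lattices, which completes the classification.

\subsection{Edges with a finite Fermi surface}

\begin{proposi}
\label{prop-finite}
Suppose that $\Sigma_E$ is finite at every gap edge $E$, and let $V$ be rapidly decaying. Then the eigenvalues of $H$ outside the interior of $\sigma(H_0)$ have finite total multiplicity.
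\end{proposi}

\Proof Since $V$ is compact, it is enough to consider one gap edge $E$ and the adjacent part of the gap. Shift the energy so that $E=0$, and suppose that $(-a,0)\cap\sigma(H_0)=\emptyset$ with $a>0$. A gap above $E$ is treated in the same way. Let $X$ be the span of the eigenvectors of $H$ with eigenvalues in $[-a/2,0]$. It has to be shown that $\dim X<\infty$.

By the \L ojasiewicz inequality \cite{BM}, $|\det M(z)|\geq c\,\dist(z,\Sigma_E)^m$ on $\TM^d$ for some integer $m\geq 1$. Hence
\begin{equation}
\label{eq-loj}
\|M(z)^{-1}\|\;\leq\;C\,\dist(z,\Sigma_E)^{-m}\;.
\end{equation}
Put $\rho(n)=(1+|n|)^{-m-d}$. One has $H_0(H_0+a)\geq0$, while $H(H+a/2)\leq0$ on $X$. So for $\phi\in X$,
$$
\|H\phi\|^2\;\leq\;-\,\frac a2\,\langle\phi|H_0+V|\phi\rangle\;\leq\;\frac12\,\|H_0\phi\|^2+C\,\|\rho\phi\|^2\;.
$$
Together with $\|H_0\phi\|\leq\|H\phi\|+C\|\rho\phi\|$ this gives
\begin{equation}
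\label{eq-X}
\|H_0\phi\|\;\leq\;C\,\|\rho\phi\|\;,\qquad\phi\in X\;.
\end{equation}
The map $g\mapsto\widehat{\rho g}$ is compact from $\ell^2(\ZM^d)$ to $C^m(\TM^d)$. Requiring all derivatives of $\widehat{\rho g}$ of order less than $m$ to vanish on $\Sigma_E$ imposes finitely many linear conditions on $g$. If $\dim X=\infty$, there is therefore an orthonormal sequence $g_\nu=\rho\phi_\nu$, with $\phi_\nu\in X$, which satisfies them. By compactness $\widehat{\rho g_\nu}\to0$ in $C^m$. Taylor's formula, the $G$-invariance of $\Sigma_E$ and \eqref{eq-loj} then give $\rho g_\nu=H_0h_\nu$ with $\|h_\nu\|\to0$. But \eqref{eq-X} implies
$$
1\;=\;\langle\phi_\nu|\rho g_\nu\rangle\;=\;\langle H_0\phi_\nu|h_\nu\rangle\;\leq\;C\,\|h_\nu\|\;,
$$
a contradiction.
\EndProof

\subsection{Edges attained on a curve}

Let $d=3$. The upper end $E$ of a bounded gap will be said to {\em carry an arc} if the following holds. Near some smooth arc in $\TM^3$ there is a smooth family of Bloch waves $\phi_z$, of quasimomentum $z$, with $\phi_z(0)\neq0$ and $H_0\phi_z=\lambda(z)\phi_z$, where $\lambda\geq E$ with equality on the arc.

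A kinetic energy whose minimum is attained in codimension two is known to produce infinitely many bound states, see \cite{HHRV} and the references there. The usual logarithmic trial functions also work in a gap.

\begin{proposi}
\label{prop-infinite}
If $E$ carries an arc and $V(n)=-\kappa\,e^{-|n|}$ with $\kappa>0$ sufficiently small, then $H$ has infinitely many eigenvalues in the gap below $E$.
\end{proposi}

\Proof Let $E=0$ and let the gap be $(-2a,0)$. Choose coordinates $(s,x)\in\RM\times\RM^2$ on an open set whose $G$-translates are disjoint, in which the arc is $\{x=0\}$. Then $0\leq\lambda\leq C|x|^2$. For a smooth function $F$ of small support and small $\delta>0$, set
$$
\psi_\delta\;=\;\frac{1}{2\pi\ln(1/\delta)}\int ds\int_{\delta^2<|x|<\delta}\frac{dx}{|x|^2}\;F(s)\,\phi_{z(s,x)}\;.
$$
By Plancherel's formula, $\psi_\delta\in\ell^2(\ZM^3)$ and $0\leq\langle\psi_\delta|H_0|\psi_\delta\rangle\leq C\|F\|_2^2/\ln(1/\delta)$. As $\delta\to0$, $\psi_\delta$ converges boundedly and pointwise to $\psi_0=\int ds\,F(s)\,\phi_{z(s,0)}$. If $F\neq0$, the values of $\psi_0$ on $\Gamma$ are the Fourier coefficients of a nonzero measure on $\TM^3/G$, so $\psi_0\neq0$. Let $F$ vary in a space of finite dimension $k$ and take $\delta$ small. This gives a $k$-dimensional space $X$, in the spectral subspace of $H_0$ above the gap, such that
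$$
\langle\psi|H_0|\psi\rangle\;<\;\frac12\,\bigl\||V|^{\frac12}\psi\bigr\|^2\;,\qquad 0\neq\psi\in X\;.
$$

Let $Q_0$ and $Q$ be the spectral projections of $H_0$ and $H$ on $(-\infty,-a]$. For small $\kappa$, independent of $k$, one has $\|V\|<a$ and $\|Q-Q_0\|<1$. So $Q$ maps $\Ran(Q_0)$ bijectively onto $\Ran(Q)$. For each $\psi\in X$ there is thus a unique $\psi'\in\Ran(Q_0)$ with $Q(\psi+\psi')=0$. If $\psi\neq0$,
$$
\langle\psi+\psi'|H|\psi+\psi'\rangle\;\leq\;\langle\psi|H_0|\psi\rangle-2a\,\|\psi'\|^2-\frac12\,\bigl\||V|^{\frac12}\psi\bigr\|^2+\bigl\||V|^{\frac12}\psi'\bigr\|^2\;<\;0\;.
$$
By the minimax principle on $\Ker(Q)$, the operator $H$ has at least $k$ eigenvalues in $(-a,0)$.
\EndProof

\subsection{Examples for non-admissible lattices}

The chessboard example of \cite{FK1} rests on the cancellation of the hopping terms in two directions. A cancellation of this kind is used here as well. For a general lattice the potential has to be tuned so that the band minimum occurs where the cancellation takes place.

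\begin{proposi}
\label{prop-example}
If $\Gamma\subset\ZM^3$ is not admissible, there is a real $\Gamma$-periodic potential with a gap edge that carries an arc.
\end{proposi}

\Proof After permuting and reflecting, there is $\omega\in G$ with $\omega_1=\omega_2\neq1$. Let $U$ be the finite group generated by $\omega_1$ and $\omega_3$. Take $W(n)=w(\omega^n)$ with
$$
w(1)\;=\;0\;,\qquad w(x)\;=\;-\,\frac{1}{\epsilon\,g_x}\quad\mbox{for }x\in U\setminus\{1\}\;.
$$
Here $\epsilon>0$ is small, and $g_x=1$ except for one value which will be changed in case (iv). On Bloch waves $z^nf(\omega^n)$ with $z\in\TM^3$, the operator $H_0$ acts as the matrix
$$
v\,S_1+\overline v\,S_1^*+\zeta\,S_3+\overline\zeta\,S_3^*+w\;,\qquad
v=z_1+z_2\,,\quad\zeta=z_3\,,\quad (S_jf)(x)=f(\omega_jx)\;,
$$
on $\CM^U$. As $\epsilon\to0$, one simple eigenvalue $\lambda(v,\zeta)$ stays bounded, with eigenvector concentrated at $x=1$. The others leave every bounded set, and at least one tends to $-\infty$. So $\min\lambda$ is the upper end of a bounded gap. It suffices to show that this minimum is attained on a curve in $\TM^3$.

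If $\omega_3=1$, the two terms with $S_3$ only add $2\,\Re e\,\zeta$ to $\lambda$. They are then omitted below, and $\zeta$ is fixed at $-1$. Eliminating the sites $x\neq1$ by a Schur complement and a Neumann series gives
\begin{equation}
\label{eq-walk}
\lambda\;=\;\sum_\pi\;h_\pi\prod_{x}\frac{\epsilon\,g_x}{1+\epsilon\,g_x\lambda}\;.
\end{equation}
The sum runs over the closed walks $\pi$ in $U$, with steps $\omega_1^{\pm1}$ and $\omega_3^{\pm1}$, which start at $1$ and do not visit $1$ in between. The factor $h_\pi$ is the product of the hopping amplitudes, and $x$ runs over the intermediate sites. By the implicit function theorem, $\lambda$ is real analytic in all the variables, including $\epsilon$ near $0$. Its expansion follows by iterating \eqref{eq-walk}, and a walk with $k$ steps first contributes at order $\epsilon^{k-1}$.

\vspace{.1cm}

\noindent {\bf (i) The case $\omega_3=\omega_1^{\pm1}$:} After a reflection, $\omega_3=\omega_1$. Being the largest eigenvalue, $\lambda$ is at least the diagonal entry $w(1)=0$. Equality holds on the curve $z_1+z_2+z_3=0$.

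\vspace{.1cm}

\noindent {\bf (ii) The case $\omega_1=-1\neq\omega_3$:} Now $\lambda$ depends on $v$ only through $r=2\,\Re e\,v\in[-4,4]$, and $\lambda(v,\zeta)=\lambda(0,\zeta)+\epsilon r^2+\Oo(\epsilon^2)$. So the minimum is attained with $|r|<4$. The level set $2\cos k_1+2\cos k_2=r$ then contains a curve.

\vspace{.1cm}

In the remaining cases $\omega_1\neq-1$ and $\omega_1\neq\omega_3^{\pm1}$. Provided $g_x=1$ at $x=\omega_1^{\pm1}$, a Taylor expansion in $v$ gives, uniformly for $|v|\leq2$,
\begin{equation}
\label{eq-taylor}
\lambda(v,\zeta)\;=\;\lambda(0,\zeta)+2\,\Re e\bigl(v\,\beta(\zeta)\bigr)+\bigl(2\epsilon+\Oo(\epsilon^2)\bigr)\,|v|^2\;,
\end{equation}
with some function $\beta$. It is enough to show that the minimum is attained at $v=0$, because $v=0$ with fixed $\zeta$ describes a circle in $\TM^3$.

\vspace{.1cm}

\noindent {\bf (iii) The case where $\omega_1$ is not a power of $\omega_3$:} No closed walk contains exactly one step $\omega_1^{\pm1}$. Hence $\beta=0$, and the claim follows from \eqref{eq-taylor}.

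\vspace{.1cm}

\noindent {\bf (iv) The case $\omega_1=\omega_3^b$:} Let $q$ be the order of $\omega_3$. After a reflection of the third coordinate, $2\leq b<q/2$. Identify $U$ with $\ZM/q\ZM$, so that the walks start at $0$ and have steps $\pm b$ and $\pm1$. At the site $1$ replace the value of $g_x$ by a parameter $g\in[-1,-\frac1{2b}]$. All estimates below are uniform in $g$. Write $\zeta^q=e^{\imath\varphi}$ with $|\varphi|\leq\pi$.

The function $\lambda(0,\zeta)$ depends only on $\varphi$ and is even in $\varphi$. The dependence first appears at order $\epsilon^{q-1}$, through the two walks going once around $U$, which contribute $2g\,\epsilon^{q-1}\cos\varphi$. Since $g<0$,
\begin{equation}
\label{eq-l0}
\lambda(0,\zeta)-\lambda(0,1)\;\geq\;c\,\epsilon^{q-1}\varphi^2\;.
\end{equation}

Each term of $\beta$ involves a walk with a single long step $+b$, whose unit steps add up to $-b$ modulo $q$. So $\zeta^b\beta(\zeta)$ is a function of $\varphi$. It is independent of $\varphi$ at all orders below $\epsilon^{q-b}$, since a dependence requires at least $q-b$ unit steps. The shortest walks in question are the $b+1$ cycles
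$$
m\;\to\;m+b\;\to\;m+b-1\;\to\;\ldots\;\to\;m\;,\qquad -b\leq m\leq0\;,
$$
started at $0$. All of them except the one with $m=-b$ visit the site $1$. Thus
$$
\beta(1)\;=\;(1+bg)\,\epsilon^b+\Oo(\epsilon^{b+1})\;.
$$
This number is real and has opposite signs at the two ends of the interval for $g$. Choose $g$ such that $\beta(1)=0$. Then $|\beta(\zeta)|\leq C\epsilon^{q-b}|\varphi|$. Now \eqref{eq-taylor} and \eqref{eq-l0} yield
$$
\lambda(v,\zeta)-\lambda(0,1)\;\geq\;c\,\epsilon^{q-1}\varphi^2-C\,\epsilon^{q-b}\,|\varphi|\,|v|+\epsilon\,|v|^2\;.
$$
The right side is non-negative for small $\epsilon$, because $2(q-b)>q$.
\EndProof

\subsection{Classification of the period lattices in dimension three}

\begin{theo}
\label{theo-class}
For a subgroup $\Gamma\subset\ZM^3$ of finite index the following are equivalent.

\vspace{.1cm}

\noindent {\rm (i)} $\Gamma$ is admissible.

\vspace{.1cm}

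\noindent {\rm (ii)} For every real $\Gamma$-periodic $W$, the Fermi surface at each gap edge is finite.

\vspace{.1cm}

\noindent {\rm (iii)} For every real $\Gamma$-periodic $W$ and every real rapidly decaying $V$, the eigenvalues of $H_0+V$ outside the interior of $\sigma(H_0)$ have finite total multiplicity.

\vspace{.1cm}

\noindent {\rm (iv)} For every real $\Gamma$-periodic $W$, every gap edge $E$ and every $k\geq0$, the solutions of $H_0\phi=E\phi$ with $\phi(n)=\Oo(|n|^k)$ form a space of finite dimension.

\vspace{.1cm}

\noindent For $\Gamma=q_1\ZM\oplus q_2\ZM\oplus q_3\ZM$ these statements hold if and only if $q_1,q_2,q_3$ are pairwise coprime.
\end{theo}

\Proof Theorem~\ref{theo-main} shows that (i) implies (ii), and Proposition~\ref{prop-finite} that (ii) implies (iii). The step from (ii) to (iv) is the argument of Kuchment and Pinchover \cite{KP}: the Fourier transform of such a solution is a distribution supported in $\Sigma_E$, whose order is bounded in terms of $k$.

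If (i) fails, take the potential of Proposition~\ref{prop-example}. Then (ii) fails, and so does (iii) by Proposition~\ref{prop-infinite}. The Bloch waves on the arc span an infinite dimensional space of bounded solutions, so (iv) fails too. The last statement follows from \eqref{eq-adm}, since $G$ is then the product of the groups of $q_j$th roots of unity.
\EndProof

\begin{rem}
{\em In the situation of Proposition~\ref{prop-infinite} the wave operators have infinite dimensional cokernel. Hence for non-admissible lattices there is no Levinson theorem in the form of a Fredholm index, as in \cite{BS}, valid for all $W$ and all exponentially decaying $V$. For admissible lattices in $\ZM^3$ this obstruction is absent at every gap edge, however degenerate its Hessian may be. By Proposition~\ref{prop-finite} it is also absent in the setting of Theorem~\ref{theo-even}.}
\hfill$\Box$
\end{rem}

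\begin{rem}
{\em Theorem~\ref{theo-main} does not extend to arbitrary real periodic hopping amplitudes. Take the periods $(1,1,3)$. Reverse the sign of the hopping inside the planes $n_3\equiv1$ modulo $3$, and put a large potential $w$ on the planes $n_3\equiv2$. The bands depend only on $k_3$ and $r=2\cos k_1+2\cos k_2$, and two of them are $\pm\sqrt{1+r^2}+\Oo(1/w)$. The edges of the gap between these two are attained on curves.}
\hfill$\Box$
\end{rem}


\appendix

\section{Facts from complex geometry}
\label{app}

The following standard facts have been used, see \cite{Mum,Chi}. A set is constructible if it is a finite union of differences of algebraic sets, and its dimension is that of its Zariski closure.

\begin{itemize}
\item Projections of constructible sets are constructible (Chevalley's theorem). A constructible set which has dimension zero, or which is relatively compact in $(\CM^*)^d$, is finite.

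\item A constructible set of dimension at least $m$ contains a nonempty Zariski open subset $Y^0$ of an irreducible variety $Y$ of dimension $m$. Some $m$ of the coordinates are algebraically independent on $Y$, and the projection of $Y^0$ to these coordinates is dense in $\CM^m$ for the usual topology.

\item If $Y\subset(\CM^*)^d$ is algebraic of complex dimension $m$, then $Y\cap\TM^d$ has real dimension at most $m$, because $\TM^d$ is totally real.

\item A proper analytic subset of a connected complex manifold has a dense and connected complement.
\end{itemize}

\begin{lemma}
\label{lem-crit}
Let $F_0$ be holomorphic on a ball $B_0\subset\CM^2$ whose center $u^0$ is a non-degenerate critical point. For every sufficiently small ball $B$ centered at $u^0$ there is $\delta>0$ with the following property. If $T$ is a complex manifold and $F$ is holomorphic on $B_0\times T$ with $|F-F_0|\leq\delta$, then each $F(\,\cdot\,,t)$ has exactly one critical point in $B$, and it depends holomorphically on $t$.
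\end{lemma}

\Proof Let $J$ be the Hessian of $F_0$ at $u^0$. If first $B$ and then $\delta$ are small, the Cauchy estimates show that $u\mapsto u-J^{-1}\nabla_uF(u,t)$ has Lipschitz constant at most $\frac12$ on $\overline B$ and moves $u^0$ by at most a quarter of the radius of $B$. So this map has a unique fixed point in $\overline B$, and it lies in $B$. The fixed point is a uniform limit of iterates which are holomorphic in $t$.
\EndProof


\end{document}
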